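\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\def\mf#1{\mathfrak{#1}}
\def\mc#1{\mathcal{#1}}
\def\ms#1{\mathsf{#1}}
\def\hat{\widehat}
\def\phi{\varphi}
\def\<{\langle}
\def\>{\rangle}
\def\pf{\noindent\textbf{Proof: }}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\numberwithin{equation}{section}

\begin{document}

\begin{center}\large\textsc{Discrete series $L$-packets via cohomological induction}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

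\begin{abstract}
For $p$ large, we construct a cohomological induction from elliptic twisted Levi subgroups of a $p$-adic group and prove that it commutes with endoscopic transfer. In depth zero it is assembled from Lusztig induction. It reduces the construction of discrete series $L$-packets, and the proof of their endoscopic character identities, to certain tame parameters, of which each group has boundedly many up to twist. Unconditionally, it yields packets satisfying all these identities for the $p$-adic counterparts of the Adams--Johnson parameters.
\end{abstract}

Let $G$ be a quasi-split connected reductive group over a $p$-adic field $F$. To a discrete parameter $\phi:W_F\times\mathrm{SL}_2\to{}^LG$ the refined local Langlands conjecture attaches a packet of discrete series representations of the inner forms of $G$. The packet should be indexed by the irreducible representations of $S_\phi=\mathrm{Cent}(\phi,\hat G)$ and should satisfy the character identities of endoscopy. DeBacker and Reeder \cite{DR09} constructed stable packets for regular parameters of depth zero. Kaletha \cite{Kal14} extended them to non-pure inner forms by means of isocrystals and proved their endoscopic transfer. Positive depth was reached in \cite{Kal19,KalSLP,FKS}. All these parameters are trivial on $\mathrm{SL}_2$ and factor through the $L$-group of a torus. For parameters non-trivial on $\mathrm{SL}_2$, the identities are known for particular groups, such as classical groups \cite{Art13} and $G_2$ \cite{Tak26}.

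Over the real numbers one passes from tori to larger subgroups by cohomological induction, and Adams and Johnson \cite{AJ87} showed that the resulting packets obey endoscopy. This paper carries out that step for $p$-adic groups. For a discrete parameter $\phi$, put
\[ C_\phi=\mathrm{Cent}(\phi(I_F),\hat G),\qquad \hat L=\mathrm{Cent}\big(\phi(P_F)\cdot Z(C_\phi)^\circ,\hat G\big), \]
where $P_F\subset I_F$ are the wild inertia and inertia groups. Then $\hat L$ is dual to an elliptic twisted Levi subgroup $L\subset G$, and $\phi$ is the composite of a parameter $\phi_L$ of $L$ with an $L$-embedding. The parameter $\phi_L$ is \emph{rigid}: it is tame, and $Z(C_{\phi_L})^\circ$ is central. We have $S_\phi=S_{\phi_L}$.

\begin{mthm}
There is a linear map $\Ind$ from the depth zero elliptic characters of the inner forms of $L$ to the elliptic characters of the inner forms of $G$. It preserves stability and commutes with endoscopic transfer. It maps the discrete series with inertial parameter $\phi_L|_{I_F}$ injectively to discrete series.
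\end{mthm}

\begin{mthm}
If rigid parameters have $L$-packets that are stable and satisfy the endoscopic character identities, then so do all discrete parameters.
\end{mthm}

The precise statements are Theorems \ref{thm:ind} and \ref{thm:red}. The number of rigid parameters of a group, up to twisting by characters, is bounded in terms of the root datum alone. Theorem B therefore replaces an infinite problem, which grows with the residue field even in depth zero, by a finite one.

We call $\phi$ \emph{cohomological} if $\phi(\mathrm{SL}_2)$ is a principal subgroup of $\hat L$. If $L$ is a torus, these are the regular supercuspidal parameters. If $L=G$, they are the twists of the Steinberg parameter. Reading $\mathrm{SL}_2$ as Arthur's $\mathrm{SL}_2$ gives the shape considered by Adams and Johnson. For these parameters no hypothesis is needed.

\begin{mthm}
For every cohomological parameter $\phi$, induction of twisted Steinberg representations gives a packet of discrete series indexed by $X^*(S_\phi)$. It is stable across inner forms and satisfies the endoscopic character identities for every $s\in S_\phi$.
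\end{mthm}

We do not prove the whole conjecture. The remaining rigid parameters, among them the unipotent parameters other than that of Steinberg, are not treated. Nor do we show that the packets exhaust the discrete series of positive depth. Throughout, $p$ is large in the sense of Section \ref{sec:not}.

The method is to expand an elliptic character in functions attached to tori, shaped like supercuspidal characters but depending on an arbitrary regular element $N$ of the Lie algebra. We call the coefficients of the expansion the symbol. A scaling argument deduces from \cite{FKS} that endoscopic transfer acts on symbols pointwise. Induction acts on them by a translation $N\mapsto X+N$, so the two commute. The work lies in showing that translation produces representations. In depth zero, we show that translation followed by a projection is Lusztig induction on all reductive quotients at once. This covers the non-uniform class functions, and no knowledge of their values is required.

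Several of the ingredients come from earlier work. The positive depth step extends to all discrete series the expansions of Kim--Murnaghan \cite{KM03}, Spice \cite{Spi21} and \cite{FKS}, and it uses the induction underlying \cite{Yu01,AFMO,DF26,Tky26}. The depth zero step rests on Waldspurger's theory of level zero \cite{Wal21} and Letellier's theorem \cite{Let05}, and it is modelled on the equivalence of Bonnaf\'e and Rouquier \cite{BR03}. Such a reduction of blocks was predicted by Dat \cite{Dat17}. Lusztig restriction to unramified twisted Levi subgroups is also used in \cite{CF26}, for a different purpose.

Section \ref{sec:sym} introduces symbols and translation. Section \ref{sec:ind} realizes translation on representations, in positive depth in \ref{sec:pos} and in depth zero in \ref{sec:zero}--\ref{sec:blocks}. Section \ref{sec:pack} constructs the packets and proves the three theorems.

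\section{Notation and conventions}\label{sec:not}

The field $F$ is finite over $\mathbb Q_p$, with uniformizer $\varpi$, valuation $\ord$, residue field $k$ of order $q$, and Galois group $\Gamma$. The character $\psi$ of $F$ is trivial on $\varpi O_F$ and not on $O_F$.

Besides $G$ we meet its inner forms, endoscopic groups, twisted Levi subgroups and connected centralizers. We assume that $p$ exceeds a constant depending only on the root datum of $G$ and the ramification index of $F/\mathbb Q_p$. The constant is chosen so that, for all these groups:
\begin{itemize}
\item every torus is tame, and $p$ is prime to the order of the Weyl group;
\item $\exp$ is defined on all topologically nilpotent elements and respects the Moy--Prasad filtrations;
\item the results of \cite{FKS,Let05,Wal21} apply.
\end{itemize}
Fix a positive definite form on the cocharacter lattice, invariant under the Weyl and Galois groups, with discriminant and coroot lengths prime to $p$. It gives compatible invariant forms $(\,,)$ on all the Lie algebras, for which $\mf g_{x,s}$ is dual to $\mf g_{x,(-s)+}$. Measures are self-dual, and are carried to the groups by $\exp$. We write $\mf g_s=\bigcup_x\mf g_{x,s}$. We let $G_x$ be the stabilizer in $G(F)$ of a point $x$ of the reduced building $\mc B(G)$.

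Let $A$ be the split center of $G$ and $\Lambda=X_*(A)(\varpi)$. Functions transform under $\Lambda$ by a fixed unitary character, adjusted as usual when we pass to another group. Volumes and compactness are understood modulo $\Lambda$. A compact element is uniquely $te^Y$, where $t$ is topologically semi-simple modulo $\Lambda$ and $Y$ is topologically nilpotent in the Lie algebra $\mf g^t$ of the connected centralizer $G^t$. For an elliptic torus $T$, the elements $t\in T(F)$ form a group $T_{\rm ts}$. If $X\in\mf g(F)$ is central, $\psi_X$ denotes the character of $G(F)$ given on compact elements by $te^Y\mapsto\psi((X,Y))$ and pulled back from $G/G_{\rm der}$. Its parameter is $\phi_X$.

As in \cite{Kal14}, inner forms $G_b$ are indexed by $b\in\mathbf B(G)_{\rm bas}=X^*(Z(\hat G)^\Gamma)$. A \emph{collection} is a family of class functions on the groups $G_b(F)$. Fix a Whittaker datum for $G$. We consider elliptic extended endoscopic triples $(H,s,{}^L\eta)$ with ${}^L\eta$ tame. Other endoscopic data and other inner forms reduce to these by twists, $z$-extensions and $z$-embeddings; see \cite{Kal18}. For a stable function $\Sigma$ on $H(F)$, define the collection $\Tr\Sigma$ by
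\[ (\Tr\Sigma)_b(\gamma)=e(G_b)\sum_{\gamma^H}\Delta(\gamma^H,\gamma)\Sigma(\gamma^H). \]
Here $\Delta$ is the normalized transfer factor without $\Delta_{IV}$, and $e$ is the Kottwitz sign. Using the trivial triple, we identify stable functions on $G(F)$ with \emph{stable collections}. We write $\Phi_\pi=|D|^{1/2}\Theta_\pi$ for the normalized character of $\pi$. By \cite[Theorems 6.1, 6.2]{Art96}, stability and transfer for combinations of discrete series characters may be checked on elliptic elements, so we restrict all class functions to these.

\section{Symbols}\label{sec:sym}

\subsection{The Fourier transform}

In this subsection $G$ may be any of the inner forms. A \emph{pair} is $(t,Y)$ with $t$ as above and $Y\in\mf g^t(F)$ arbitrary. It is elliptic if its centralizer is an elliptic maximal torus. Let $\mc H(G)$ be the Hilbert space of invariant functions on elliptic pairs, with norm
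\[ \|\Phi\|^2=\sum_T\frac{1}{|W(T)|\vol T(F)}\sum_{t\in T_{\rm ts}/\Lambda}\int_{\mf t(F)}|\Phi(t,Y)|^2dY . \]
Here $T$ runs over the classes of elliptic maximal tori and $W(T)=N_G(T)(F)/T(F)$. Let $P$ be restriction to topologically nilpotent $Y$. The map $(t,Y)\mapsto te^Y$ identifies $P\mc H(G)$ with the space of elliptic class functions.

A test function $f$ is \emph{cuspidal} if its non-elliptic regular orbital integrals vanish. Write $O_f$ for its normalized elliptic orbital integrals, taken over $G(F)/\Lambda$. Then $\tr\pi(\bar f)=\<\Phi_\pi,O_f\>$, and the discrete series characters are orthonormal \cite{Kaz86}.

\begin{lem}\label{lem:crit}
Let $f$ be cuspidal, with $\|O_f\|=1$ and $f(1)>0$. If $\tr\pi(\bar f)\in\mathbb Z$ for all discrete series $\pi$, then $O_f$ is the character of a discrete series of formal degree $f(1)$.
\end{lem}
\pf The Plancherel formula reads $f(1)=\sum_\pi d(\pi)\tr\pi(\bar f)$, summed over the discrete series. By Bessel's inequality exactly one trace is non-zero, and it equals $1$.\qed
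\medskip

A class function $f$ on a compact open subgroup $K$ is regarded as the test function $f/\vol K$. Its \emph{sections} are the functions $f_t(Y)=f(te^Y)$ on $\mf g^t$, supported on topologically nilpotent elements. The orbital integrals of $f$ are the sums of those of $f_t/\vol Z_K(t)$, over the $K$-classes of $t$.

Put $\hat f_t(N)=\int f_t(Y)\psi(-(N,Y))dY$. This transform preserves cuspidality. By the local trace formula for Lie algebras \cite{Wal95}, it induces a unitary operator $\Phi\mapsto\hat\Phi$ on $\mc H(G)$. We call $\hat\Phi$ the \emph{symbol} of $\Phi$. For cuspidal $f$, the symbol of $O_f$ is given by the orbital integrals of the $\hat f_t$.

Let $\hat\iota^{\,t}(N,Y)$ be Waldspurger's normalized Fourier transform of the orbital integral at $N$ on $\mf g^t$. Put
\[ \beta_{t,N}(t',Y)=\sum_{g\in G^t(F)\backslash G(F),\ {}^gt'=t}\hat\iota^{\,t}(N,{}^gY). \]
Fourier inversion then says
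\begin{equation}\label{eq:inv}
\Phi=\sum_T|W(T)|^{-1}\sum_{t\in T_{\rm ts}}\int_{\mf t(F)}\hat\Phi(t,N)\,\beta_{t,N}\,dN .
\end{equation}

\subsection{Endoscopic transfer of symbols}

Now $G$ is quasi-split. Let $N\in\mf g(F)$ be regular elliptic, with centralizer $T$. Within its stable class, choose $N$ conjugate into the Kostant section of our Whittaker datum. Each $j\in\mathbf B(T)$ then gives an embedding of $T$ into some $G_b$.

Let $\zeta:{}^LT\to{}^LG$ be a tame admissible embedding. Write it as the embedding of \cite{LS87} for some tame $\chi$-data, twisted by a depth zero character $\theta$. For $t\in T_{\rm ts}$ and $J=G_b^t$, put
\[ c_{N,\zeta}(t)=e(G_b)e(J)\,\epsilon\big(X^*(T_G)-X^*(T_J),\psi\big)\,\theta(t)\prod_{\alpha(t)\neq1}\chi_\alpha\Big(\frac{\alpha(t)-1}{(N,H_\alpha)}\Big). \]
Here $T_G$ and $T_J$ are the minimal Levi subgroups of the quasi-split forms, and $\alpha$ runs over Galois orbits of roots. The result does not depend on the $\chi$-data \cite[\S4.6]{Kal19}. Define
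\[ \Theta_{N,\zeta,j}=\sum_{t\in T_{\rm ts}}c_{N,\zeta}(t)\,\beta_{t,N}. \]
The following is the special case of \cite[\S4.3 and Theorem 4.4.4]{FKS} that we need, translated to isocrystals by \cite{Kal18}.

\begin{fct}\label{fct:fks}
Assume $\ord d\alpha(N)<0$ for all roots $\alpha$. Then the functions $P\Theta_{N,\zeta,j}$, for $j\in\mathbf B(T)$, are the normalized characters of the supercuspidal packet with parameter $\zeta\circ\phi_N$. The packet is stable and satisfies the endoscopic identities, the member $j$ being weighted by $\<j,s\>$ for $s\in\hat T^\Gamma$.
\end{fct}

\begin{lem}\label{lem:toral}
In this situation the symbol of $P\Theta_{N,\zeta,j}$ equals $c_{N,\zeta}(t)/\vol\mf t_0$ on $T_{\rm ts}\times(N+\mf t_0)$. It vanishes off the conjugates of this set.
\end{lem}
\pf Let $\Phi$ be the function with that symbol. By \eqref{eq:inv} it is the average of $\Theta_{N',\zeta,j}$ over $N'\in N+\mf t_0$. All these $N'$ give the same representation $\pi$, so $P\Phi=\Phi_\pi$. Also $\|\Phi\|^2=(\vol\mf t_0\vol\mf t_{0+})^{-1}=1=\|\Phi_\pi\|^2$. Hence $\Phi=P\Phi$.\qed
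\medskip

For even $m\geq0$, the transfer factor at $(t^He^{Y^H},te^Y)$ is unchanged when $Y^H$ and $Y$ are multiplied by $p^m$. Indeed $\Delta_{III}$ depends only on $t$, by tameness. In $\Delta_{II}$ some arguments of the $\chi_\alpha$ are multiplied by $p^m$ times a principal unit, which has no effect. So $\Delta$, and with it $\Tr$, extends uniquely to all pairs in a way invariant under this scaling.

\begin{pro}\label{pro:torus}
The stability and endoscopic identities of Fact \ref{fct:fks} hold for the functions $\Theta_{N,\zeta,j}$, for every regular elliptic $N$ and on all elliptic pairs.
\end{pro}
\pf For even $m$ we have $\hat\iota^{\,t}(p^{-m}N,p^mY)=\hat\iota^{\,t}(N,Y)$ and $c_{p^{-m}N,\zeta}=c_{N,\zeta}$. The element $p^{-m}N$ is still conjugate into the Kostant section. Hence
\[ \Theta_{N,\zeta,j}(t,Y)=\Theta_{p^{-m}N,\zeta,j}(t,p^mY). \]
For large $m$, Fact \ref{fct:fks} applies to the right side.\qed
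\medskip

For fixed $N$ and $j$, the $c_{N,\zeta}$ form a basis of the functions on $T_{\rm ts}$. So for a collection $\Phi$ we can write $\hat\Phi(t,N)=\sum_\zeta\Phi^\sharp(N,\zeta,j)c_{N,\zeta}(t)$. Then \eqref{eq:inv} becomes
\[ \Phi=\int\sum_{\zeta,j}\Phi^\sharp(N,\zeta,j)\,\Theta_{N,\zeta,j}\,dN, \]
an integral over stable classes.

\begin{cor}\label{cor:tr}
A collection $\Phi$ is stable if and only if $\Phi^\sharp$ is independent of $j$. If $\Sigma$ is stable on $H$, then
\[ (\Tr\Sigma)^\sharp(N,\zeta,j)=\sum\<j,s\>\,\Sigma^\sharp(N^H,\zeta^H), \]
the sum being over the stable classes of $(N^H,\zeta^H)$ that map to that of $(N,\zeta)$.
\end{cor}
\pf Up to a constant depending on $T$, the value $\Phi^\sharp(N,\zeta,j)$ is $\<\Phi,\Theta_{N,\zeta,j}\>$. Let $\kappa$ be a non-trivial character of $\ker(\mathbf B(T)\to\mathbf B(G))$. By Proposition \ref{pro:torus}, $\sum_j\kappa(j)\Theta_{N,\zeta,j}$ is a transfer from a proper endoscopic group (with a $z$-pair if necessary). It is therefore orthogonal to stable functions. So $\Phi^\sharp$ is constant on that kernel when $\Phi$ is stable. Everything else follows by applying Proposition \ref{pro:torus} under the integral sign.\qed

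\subsection{Translation}\label{sec:transl}

Let $L$ be a quasi-split elliptic twisted Levi subgroup, given up to stable conjugacy. Let $\xi:{}^LL\to{}^LG$ be a tame admissible embedding; these exist by \cite[\S6]{KalDC}. Roots of $G$ that are not roots of $L$ are called \emph{outer}. Let $r\geq0$, and let $X\in\mf l(F)$ be central with
\[ \ord d\alpha(X)\leq-r\quad\text{for all outer }\alpha. \]
We embed $L$ in $G$ so that the point of the Kostant section over $X$ has Jordan decomposition $X+E$. We give $L$ the Whittaker datum whose Kostant section passes through $E$. For $b\in\mathbf B(L)_{\rm bas}$ we obtain $L_b\subset G_b$.

\begin{lem}\label{lem:base}
Let $N,N'\in\mf l_{(-r)+}$ be semi-simple.
\begin{enumerate}
\item Any element of $G(\bar F)$ conjugating $X+N$ to $X+N'$ lies in $L(\bar F)$.
\item If $N$ is regular and conjugate into the Kostant section of $L$, then $X+N$ is conjugate into that of $G$.
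\end{enumerate}
\end{lem}
\pf (1) We may assume that $N$ and $N'$ lie in one torus and that the element is in the Weyl group. Let $W'$ be the group of $w$ such that $wX-X$ has depth $>-r$. The average of $X$ over $W'$ is congruent to $X$, so no outer root vanishes on it. Its stabilizer, which contains $W'$, thus lies in the Weyl group of $L$.

(2) By \cite[Theorem 5.1]{Kot99}, the position of a regular element relative to the Kostant section is a splitting invariant, with the values of the roots as $a$-data. Replacing $N$ by $p^mN$ with $m$ even multiplies the $a$-data of $N$ and of $X+N$ by squares and principal units. This does not change the invariant \cite[2.3]{LS87}. So we may take $N$ small, and replace it by the point of the Kostant section of $L$ over it, which is close to $E$. The $G(F)$-conjugates of the Kostant section of $G$ form an open set containing $X+E$.\qed
\medskip

Let $\Phi$ be a collection on $L$ whose symbol is supported in $\mf l_{(-r)+}$. Define a collection $U_X\Phi$ on $G$ by
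\[ (U_X\Phi)^\sharp(X+N,\xi\zeta,j)=\Phi^\sharp(N,\zeta,j), \]
and by zero at all other arguments. Equivalently,
\begin{equation}\label{eq:sigma}
\widehat{U_X\Phi}(t,X+N)=\sigma\cdot\hat\Phi(t,N),\qquad \sigma=c^G_{X+N,\xi\zeta}(t)/c^L_{N,\zeta}(t).
\end{equation}
By Lemma \ref{lem:base}, $U_X$ is well defined and is an isometry. Twisting $\xi$ by a tame cocycle in $Z(\hat L)$ amounts to twisting $\Phi$ first by the corresponding character.

Let $(H,s,{}^L\eta)$ be a triple with $s\in\hat L$, such that the intersection of the images of ${}^L\eta$ and $\xi$ maps onto $W_F$. Then $\hat H\cap\hat L$ is dual to a twisted Levi subgroup $H_L$ of $H$, and $X$ is central in $\mf h_L$. Choose a tame admissible $\xi_H:{}^LH_L\to{}^LH$, and define ${}^L\eta_L$ by ${}^L\eta\circ\xi_H=\xi\circ{}^L\eta_L$. Then $(H_L,s,{}^L\eta_L)$ is a triple for $L$.

\begin{pro}\label{pro:comm}
The operator $U_X$ preserves stability, and $\Tr\circ\,U^H_X=U_X\circ\Tr$ on stable collections for $H_L$.
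\end{pro}
\pf Apply Corollary \ref{cor:tr}. Both composites send the stable function attached to $(N,\zeta)$ to $\sum_j\<j,s\>\Theta_{X+N,\zeta',j}$, where $\zeta'={}^L\eta\,\xi_H\,\zeta=\xi\,{}^L\eta_L\,\zeta$. The indices $j$ agree by Lemma \ref{lem:base}(2).\qed

\section{Induction}\label{sec:ind}

In this section $X$ has depth $-r$, and $\ord d\alpha(X)=-r$ for all outer $\alpha$. For $r>0$, \cite[\S4.2]{FKS} attaches to $X$ a set of $\chi$-data for the roots of $Z(L)^\circ$, and hence an embedding $\xi$. We use this embedding. It is unchanged when $X$ is multiplied by an even power of $p$, and for $r=0$ we use the one attached to $p^{-2}X$. When $b$ is fixed we write $L\subset G$ for $L_b\subset G_b$. We let $\mf m$ be the orthogonal complement of $\mf l$.

\subsection{Positive depth}\label{sec:pos}

Let $r>0$ and $x\in\mc B(L)$. Put
\[ J_x=\exp(\mf l_{x,r}+\mf m_{x,r/2}),\qquad K_x=L_xJ_x,\qquad V=\mf m_{x,r/2}/\mf m_{x,r/2+}. \]
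The space $V$ is symplectic for $\psi((X,[\,,]))$. Let $\kappa_x$ be Yu's Weil--Heisenberg representation of $K_x$ attached to $\psi_X$ \cite{Yu01}, twisted by the character $\epsilon_x$ of \cite[Theorem 3.4]{FKS}. That theorem states that $\epsilon_x=\epsilon_{\sharp,x}\epsilon_\flat\epsilon_f$ on every maximal torus whose building contains $x$. Only the first factor depends on $x$.

For topologically semi-simple $t\in L_x$, let $\varsigma(t)=\pm1$ be $\epsilon_x(t)$ times the trace of $t$ in the Weil representation of $V/V^t$. Take a maximal torus $T\ni t$ of $L$ with $x\in\mc B(T)$. By G\'erardin's formula \cite{Ger77}, this trace is $\epsilon_{\sharp,x}(t)(-1)^{n(t)}$. Here $n(t)$ is the number of symmetric Galois orbits of roots $\alpha$ that occur in $V$ and have $\alpha(t)\neq1$. Thus
\begin{equation}\label{eq:sign}
\varsigma(t)=\epsilon_\flat(t)\,\epsilon_f(t)\,(-1)^{n(t)}.
\end{equation}
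Symmetric roots are constant on $\mc B(T)$, and any two fixed points of $t$ lie in one such $\mc B(T)$. So $\varsigma(t)$ is independent of $x$. It is also unchanged when $X$ is multiplied by an even power of $p$.

\begin{lem}\label{lem:weil}
For topologically nilpotent $Y\in\mf l^t_{x,0}+\mf m^t_{x,r/2}$,
\[ \tr\kappa_x(te^Y)=\varsigma(t)\,|V^t|^{1/2}\operatorname*{average}_{h\in J_x^t}\psi((X,{}^hY)). \]
\end{lem}
\pf Write $V=V^t\oplus V'$. The element $te^Y$ acts on the tensor product of the Weil--Heisenberg representation for $V^t$ and the Weil representation for $V'$. At an element $g$ with $g-1$ invertible, the Weil character depends only on $\det(g-1)$ \cite{Tho08}. So the second factor, together with $\epsilon_x$, contributes $\varsigma(t)$. This reduces us to $t=1$.

Now $e^Y\in L_{y,0+}J_x$ for some $y$ near $x$. Choose a Lagrangian in $V$ stable under $L_{y,0+}$, and let $\mf q$ be the sum of $\mf l_{y,0+}$ and its preimage in $\mf m_{x,r/2}$. On $L_{y,0+}J_x$, the representation $\kappa_x$ is induced from the character $e^Z\mapsto\psi((X,Z))$ of $\exp\mf q$. The average of $\psi((X,{}^hZ))$ over $h\in J_x\cap\exp\mf q$ is $\psi((X,Z))$ if $Z\in\mf q$, and $0$ otherwise. The formula for an induced character gives the claim.\qed

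\begin{lem}\label{lem:orb}
Let $\rho$ be a representation of $L_x/L_{x,r}=K_x/J_x$. Put $f=\tr\rho$ and $f^G=\tr(\kappa_x\otimes\rho)$. At a regular semi-simple pair, the normalized orbital integral of the Fourier transformed sections of $f^G$ vanishes unless the pair is conjugate to $(t,X+N)$ with $t\in L(F)$ and $N\in\mf l^t_{(-r)+}$. There it equals $\varsigma(t)$ times that of $f$ at $(t,N)$.
\end{lem}
\pf The groups $K_x$ and $L_x$ have the same classes of topologically semi-simple elements. Fix $t$, and put
\[ a=\vol\mf m^t_{x,r/2},\qquad a_+=\vol\mf m^t_{x,r/2+},\qquad \delta=|\det(\operatorname{ad}X|\mf m^t)|. \]
The lattice dual to $\mf m^t_{x,r/2}$ is $\mf m^t_{x,(-r/2)+}=[X,\mf m^t_{x,r/2+}]$. Hence $aa_+\delta=1$ and $|V^t|^{1/2}=a\delta^{1/2}$. Also $\vol Z_{K_x}(t)=a\vol Z_{L_x}(t)$.

The average in Lemma \ref{lem:weil} does not affect orbital integrals. So, after dividing by $\vol Z_{L_x}(t)$, the section of $f^G$ may be replaced by
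\[ \varsigma(t)\,\delta^{1/2}f_t(Y_{\mf l})\,\psi((X,Y))\,1_{\mf m^t_{x,r/2}}(Y_{\mf m}). \]
Its Fourier transform is
\[ \varsigma(t)\,a\,\delta^{1/2}\hat f_t(N_{\mf l}-X)\,1_{\mf m^t_{x,(-r/2)+}}(N_{\mf m}). \]
The function $\hat f_t$ is supported in $\mf l^t_{x,(-r)+}$ and is invariant under $\mf l^t_{x,0+}$. By Hensel's lemma, conjugation gives a bijection
\[ \exp(\mf m^t_{x,r/2+})\times(X+\mf l^t_{x,(-r)+})\longrightarrow X+\mf l^t_{x,(-r)+}+\mf m^t_{x,(-r/2)+}. \]
It changes the $\mf l$-component only by an element of $\mf l^t_{x,0+}$. By Lemma \ref{lem:base}(1), the orbital integral at $X+N$ is therefore $\varsigma(t)aa_+\delta^{1/2}$ times that of $\hat f_t$ at $N$. The discriminant supplies another factor $\delta^{1/2}$.\qed

\begin{lem}\label{lem:signs}
The factor $\sigma$ in \eqref{eq:sigma} equals $\varsigma(t)$.
\end{lem}
\pf Multiplying $X$ and $N$ by $p^{-m}$, with $m$ even, changes neither side. So we may assume that Fact \ref{fct:fks} applies to $N$ in $L$. The representation attached to $(N,\zeta,j)$ is compactly induced from a representation $\rho$ of $L_y$, where $\mc B(T)=\{y\}$.

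The one attached to $(X+N,\xi\zeta,j)$ is compactly induced from $\kappa_y\otimes\rho$. Indeed its Yu datum is obtained by adding the step $(L,\psi_X)$. Its $\chi$-data are obtained by adding those inflated from $Z(L)^\circ$ \cite[\S4.2]{FKS}, which composes the embedding of ${}^LT$ with $\xi$ \cite[Proposition 6.9]{KalDC}. Now compare the two symbols, using Lemma \ref{lem:toral} and Lemma \ref{lem:orb}.\qed

\begin{pro}\label{pro:pos}
Let $\pi$ be a discrete series of $L(F)$ of depth $<r$. Then $U_X\Phi_\pi$ is the character of a discrete series of $G(F)$. It has depth at most $r$ and formal degree $|\det(\operatorname{ad}X|\mf m)|^{1/2}d(\pi)$.
\end{pro}
\pf Let $r'$ be the depth of $\pi$. Subdivide $\mc B(L)$ so that $L_{x,r'+}$ is constant on facets. The resolution of Schneider and Stuhler \cite{SS97}, available for fractional depth by \cite{BS20}, gives the cuspidal Euler--Poincar\'e function
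\[ f=\sum_x\pm\tr\rho_x,\qquad O_f=\Phi_\pi,\qquad f(1)=d(\pi). \]
Here $x$ runs over the barycenters of facets modulo $L(F)$, and $\rho_x$ is $\pi^{L_{x,r'+}}$ twisted by the orientation character.

Put $f^G=\sum_x\pm\tr(\kappa_x\otimes\rho_x)$. Since $\varsigma$ is independent of $x$, Lemma \ref{lem:orb} shows that $f^G$ is cuspidal. With Lemma \ref{lem:signs} it also gives $O_{f^G}=U_X\Phi_\pi$, which has norm $1$. The traces of $\bar f^G$ are integers. The volume computation for $t=1$ gives $f^G(1)=|\det(\operatorname{ad}X|\mf m)|^{1/2}f(1)$. So Lemma \ref{lem:crit} applies. The resulting representation contains some $\kappa_x\otimes\rho'$ with $\rho'\subset\rho_x$, and hence has depth at most $r$.\qed

\subsection{Characters of depth zero}\label{sec:zero}

For $x\in\mc B(G)$, let $C_x$ be the space of class functions on $\ms G_x=G_x/G_{x,0+}$. If $y\neq x$ is close enough to $x$, then $G_y\subset G_x$ and $G_{y,0+}\supset G_{x,0+}$. So induction maps $C_y$ to $C_x$. Let $C_x^c$ be the orthogonal complement of the images of all these maps.

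A function lies in $C_x^c$ exactly when each of its sections is a cuspidal function on the finite Lie algebra $\mf g^t_{x,0:0+}$ and vanishes unless $x$ is a vertex of $\mc B(G^t)$. So this is the space of cuspidal functions used by Waldspurger. Let $\mc E^0(G)\subset\mc H(G)$ be the span of the characters of depth zero. It is finite-dimensional. Let $\pr$ be the orthogonal projection onto it. We use the following results of \cite{Wal21}.

\begin{fct}\label{fct:wal}\
\begin{enumerate}
\item Elements of $C_x^c$ are cuspidal test functions. Orbital integrals give an isometry from $\bigoplus_{x\in G(F)\backslash\mc B(G)}C_x^c$ onto $\mc E^0(G)$. The $x$-component of $\Phi_\pi$ is the projection of $\tr\pi^{G_{x,0+}}$ to $C_x^c$.
\item For $\pi$ of depth zero and every $t$, the function $\Theta_\pi(te^Y)$ is a combination of Fourier transforms of nilpotent orbital integrals, on the whole topologically nilpotent set of $\mf g^t$.
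\item An invariant system of linear forms on the spaces $C_x$, compatible with the induction maps, is the restriction of an invariant distribution.
\item The projection $\pr$ preserves stability and commutes with $\Tr$.
\end{enumerate}
\end{fct}

If $\Psi\in\mc E^0(G)$ corresponds to the invariant family $(f_x)$, then
\begin{equation}\label{eq:sym0}
\hat\Psi(t,N)=|D^{G^t}(N)|^{1/2}\sum_x\hat f_{x,t}(N).
\end{equation}
The sum is over the $x$ with $t\in G_x$ and $N\in\mf g^t_{x,0}$. The function $\hat f_{x,t}$ is the unitary Fourier transform of the section on the finite Lie algebra.

\begin{lem}\label{lem:lift}
Every $\Psi\in\mc E^0(G)$ equals $\pr\Psi'$ for some $\Psi'$ whose symbol is supported in $\mf g_{0+}$. If $\Psi$ is stable, then $\Psi'$ can be taken stable.
\end{lem}
\pf Let $Q$ be the operator that restricts symbols to $\mf g_{0+}$. By Corollary \ref{cor:tr} it preserves stability. So it suffices to show that $\pr\circ\,Q$ is injective on $\mc E^0(G)$.

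Suppose $\pr Q\Psi=0$, where $\Psi=O_f$ with $f$ cuspidal. Then $\|Q\Psi\|^2=\<\pr Q\Psi,\Psi\>=0$. So all regular orbital integrals of the Fourier transformed sections of $f$ vanish near $0$. By the Shalika germ expansion, their nilpotent orbital integrals vanish too. By Fact \ref{fct:wal}(2), $\Psi$ is orthogonal to all characters of depth zero, so $\Psi=0$.\qed

\subsection{Lusztig induction}\label{sec:lus}

Now let $r=0$. For $x\in\mc B(L)$, the group $\ms L_x^\circ$ is the centralizer in $\ms G_x^\circ$ of the reduction of $X$. It is a Levi factor of a parabolic subgroup over $\bar k$, defined by a cocharacter of the maximal unramified torus $Z\subset Z(L)$. The whole group $\ms L_x$ normalizes this parabolic and acts on its Deligne--Lusztig variety. This defines Lusztig induction from $\ms L_x$ to $\ms G_x$ \cite{DM94}.

Put $\varepsilon(t)=(-1)^{\mathrm{rk}_FG^t-\mathrm{rk}_FL^t}$. Let $R_x:C_x(L)\to C_x(G)$ be $\varepsilon(1)$ times Lusztig induction, and let ${}^*R_x$ be its adjoint. We need three facts.
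\begin{itemize}
\item The section of ${}^*R_xf$ at $t$ is $\varepsilon(1)\,{}^*R(f_t)$, where ${}^*R$ is Lusztig restriction from $\mf g^t_{x,0:0+}$ to $\mf l^t_{x,0:0+}$ \cite[\S2]{DM94}.
\item The operator ${}^*R$ is transitive and independent of the parabolic \cite{BM11}. Hence $R_x$ commutes with the induction maps from $C_y$ to $C_x$, and ${}^*R_x$ maps $C^c_x(G)$ to $C^c_x(L)$.
\item The operator ${}^*R$ commutes with the unitary Fourier transform up to the sign $\varepsilon(t)$. It also satisfies ${}^*R(u)(X+N)=u(X+N)$ for nilpotent $N$ \cite{Let05}.
\end{itemize}
Define $\Res:\mc E^0(G_b)\to\mc E^0(L_b)$ by $(f_x)\mapsto({}^*R_xf_x)_{x\in\mc B(L_b)}$. Let $\mc I$ be its adjoint, viewed as a map from collections on $L$ to collections on $G$.

\begin{lem}\label{lem:sign0}
For $r=0$ we have $\sigma=\varepsilon(1)\varepsilon(t)$.
\end{lem}
\pf Scale by $p^{-2}$. By Lemma \ref{lem:signs}, $\sigma$ is given by \eqref{eq:sign} with $V\cong\mf m_{x,0:0+}$. The characters $\epsilon_\flat$ and $\epsilon_f$ are products over outer roots whose restriction to $Z(L)^\circ$ is sent to its negative by an element of inertia \cite[Definition 3.1]{FKS}. There are no such roots, because $d\alpha(X)$ is a unit. So $\sigma=(-1)^{n(t)}$.

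Decompose $V$ into the spaces $V_\lambda$ attached to the Frobenius orbits of weights $\lambda$ of $Z$. Let $k_\lambda$ be the field of definition of $\lambda$. A symmetric orbit of roots lies over a symmetric $\lambda$, and contributes an odd number to $\dim_{k_\lambda}V_\lambda$. A pair of opposite asymmetric orbits over a symmetric $\lambda$ contributes an even number. Hence
\[ n(t)\equiv\sum_{\lambda\text{ symmetric}}\big(\dim_{k_\lambda}V_\lambda-\dim_{k_\lambda}V_\lambda^t\big)\pmod 2. \]
For a maximal torus of a connected reductive group over $k$, the difference between the $k$-ranks of the group and the torus has the parity of the number of symmetric orbits of roots. Apply this, with the same count, to $\ms L^\circ_x\subset\ms G^\circ_x$ and to the connected centralizers of $t$. The two sums on the right give $\varepsilon(1)$ and $\varepsilon(t)$.\qed

\begin{pro}\label{pro:key}
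If the symbol of $\Phi$ is supported in $\mf l_{0+}$, then $\pr U_X\Phi=\mc I\pr\Phi$.
\end{pro}
\pf Let $\Psi\in\mc E^0(G)$ correspond to $(f_x)$. Let $(t,N)$ be an elliptic pair of $L$ with $N$ topologically nilpotent. If $X+N\in\mf g^t_{x,0}$, then $x\in\mc B(L^t)$ \cite[Lemma 2.3.3]{KM03}. For such $x$, the reduction of $N$ is nilpotent, and
\[ \hat f_{x,t}(X+N)={}^*R(\hat f_{x,t})(X+N)=\varepsilon(t)\,\widehat{{}^*Rf_{x,t}}(X+N)=\varepsilon(t)\,\widehat{{}^*Rf_{x,t}}(N). \]
The last equality holds because ${}^*Rf_{x,t}$ is supported on nilpotent elements, and these are orthogonal to the central element $X$.

We have $|D^{G^t}(X+N)|=|D^{L^t}(N)|$. Summing over $x$ with \eqref{eq:sym0} and using Lemma \ref{lem:sign0}, we obtain
\[ \hat\Psi(t,X+N)=\sigma\cdot\widehat{\Res\Psi}(t,N). \]
By \eqref{eq:sigma}, this says $\<U_X\Phi,\Psi\>=\<\Phi,\Res\Psi\>$.\qed

\begin{thm}\label{thm:lus}
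The operator $\mc I$ preserves stability. For a triple as in Section \ref{sec:transl}, we have $\Tr\circ\,\mc I^H=\mc I\circ\Tr$ on the stable collections in $\mc E^0(H_L)$.
\end{thm}
\pf By Lemma \ref{lem:lift}, write a stable $\Sigma$ as $\pr\Sigma'$, with $\Sigma'$ stable and its symbol supported on topologically nilpotent elements. By Corollary \ref{cor:tr}, the symbol of $\Tr\Sigma'$ has the same property. Propositions \ref{pro:key} and \ref{pro:comm} and Fact \ref{fct:wal}(4) show that $\mc I^H\Sigma=\pr U^H_X\Sigma'$ is stable. They also give
\[ \Tr\mc I^H\Sigma=\pr\Tr U_X^H\Sigma'=\pr U_X\Tr\Sigma'=\mc I\pr\Tr\Sigma'=\mc I\Tr\Sigma. \qquad\qed \]

For any other tame admissible $\xi$, we define $\mc I$ by first twisting by the appropriate character. Proposition \ref{pro:key} then still holds.

The operators $\mc I$ are independent of $X$ on stable collections. They are also transitive along composites of embeddings. Indeed Lusztig induction is transitive, and the sign in Lemma \ref{lem:sign0} is multiplicative in towers. The ratio $\sigma$ is multiplicative too: the $\chi$-data of the outer roots are unramified here, so it does not matter which units serve as their $a$-data.

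\subsection{Irreducibility in depth zero}\label{sec:blocks}

Let $S\subset G_b$ be a maximally unramified maximal torus, and $\theta$ a character of $S(F)_0/S(F)_{0+}$. Then $\theta$ gives a tame class in $H^1(I_F,\hat S)$. Let $\hat T$ be the pinned torus of $\hat G$ and $W$ its Weyl group. Choose an $I_F$-equivariant admissible isomorphism $\iota:\hat S\to\hat T$; it is unique up to $W^{I_F}$. We obtain a $W^{I_F}$-orbit in $H^1(I_F,\hat T)$, that is, a tame inertial parameter $\tau:I_F\to{}^LG$ up to conjugacy.

Grouping geometric Lusztig series by this invariant gives decompositions $C_x=\bigoplus_\tau C_{x,\tau}$, compatible with the induction maps. So $C^c_x$ and $\mc E^0(G)$ decompose accordingly. Each irreducible representation of depth zero belongs to a single $\tau$, its \emph{inertial parameter} \cite{DL22}.

\begin{thm}\label{thm:block}
Let $r=0$. Let $\tau$ be the restriction to $I_F$ of a tame parameter of $L$, and assume $\mathrm{Cent}(\xi\tau,\hat G)\subset\hat L$. Then, for collections, $\mc I$ is unitary from $\mc E^0(L)_\tau$ onto $\mc E^0(G)_{\xi\tau}$. It induces a bijection between the discrete series with these inertial parameters, and it preserves formal degrees.
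\end{thm}
\pf We may assume that $\xi$ is the embedding fixed at the start of this section. On $I_F$ it is the standard inclusion of a standard Levi subgroup.

\underline{Step 1: pairs.} An element of $W^{I_F}$ fixing $\tau\in H^1(I_F,\hat T)$ has a representative centralizing $\xi\tau$. So it lies in the Weyl group $W_L$ of $L$. Let $(S,\theta)$ be a pair in $G_b$ with parameter $\xi\tau$. It follows that the $\iota$ which carry $\theta$ into the $W_L^{I_F}$-orbit of $\tau$ form a single $W_L^{I_F}$-orbit. They all transport $X$ to the same element $X_{S,\theta}\in\mf s(F^{\rm ur})$.

The Frobenius of $L$ fixes $X$ and preserves the orbit of $\tau$, so $X_{S,\theta}$ is $F$-rational. By construction, $X_{S,\theta}$ is equivariant under geometric conjugation of pairs. It is the only conjugate $X'\in\mf s(F)$ of $X$ for which $(S,\theta)$ has parameter $\tau$ in the centralizer $L'$ of $X'$.

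\underline{Step 2: finite groups.} Fix $x\in\mc B(G_b)$. Let $\mc X_x$ be the set of stable conjugates $X'\in\mf g_{x,0}$ of $X$. Two of these with geometrically conjugate reductions are conjugate under $G_{x,0}$, by Lang's theorem and Hensel's lemma. By Step 1, the geometric series of $\ms G_x^\circ$ with parameter $\xi\tau$ therefore correspond bijectively to pairs consisting of
\begin{itemize}
\item a class $X'\in\mc X_x/G_{x,0}$, and
\item a geometric series of $\ms L'^\circ_x$ with parameter $\tau$.
\end{itemize}
Also by Step 1, the centralizer of the dual semi-simple element lies in the dual of $\ms L'^\circ_x$. By \cite[\S11]{BR03}, on these series the cohomology of the Deligne--Lusztig variety lies in a single degree, of parity $\varepsilon(1)$, and it induces a Morita equivalence.

The group $\ms L'_x$ acts compatibly on this bimodule. The stabilizer in $G_x$ of the class of $X'$ is $L'_xG_{x,0}$. So the equivalence extends to the disconnected groups \cite{Mar96}. Hence
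\begin{equation}\label{eq:morita}
\bigoplus R_x:\ \bigoplus_{X'\in\mc X_x/G_x}C_{x,\tau}(L')\longrightarrow C_{x,\xi\tau}(G)
\end{equation}
is unitary.

\underline{Step 3: cuspidal parts.} The map \eqref{eq:morita} sends functions induced from a nearby point $y$ to functions induced from $y$. It maps the first span onto the second, because \eqref{eq:morita} is surjective at $y$ and $\mc X_y\subset\mc X_x$. So it is unitary on the cuspidal subspaces.

The $G_b(F)$-classes of $X'$ correspond to the elements of $\mathbf B(L)_{\rm bas}$ over $b$. So the $G_b(F)$-classes of $(x,X')$ with $X'\in\mc X_x$ are the orbits of points in the buildings of these inner forms of $L$. By Fact \ref{fct:wal}(1), $\mc I=\bigoplus R_x$ is unitary from $\mc E^0(L)_\tau$ onto $\mc E^0(G)_{\xi\tau}$.

\underline{Step 4: discrete series.} Let $\pi$ be a discrete series of $L(F)$ with parameter $\tau$. Let $f=\sum f_x$ be its cuspidal function from Fact \ref{fct:wal}(1), so that $f(1)=d(\pi)$. Put $f^G=\sum R_xf_x$. It is cuspidal, and $O_{f^G}=\mc I\Phi_\pi$ has norm $1$. We have
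\[ R_xf_x(1)=[\ms G_x:\ms L_x]\,q^{(\dim\ms L_x-\dim\ms G_x)/2}f_x(1),\qquad \vol G_x=|\ms G_x/\Lambda|\,q^{-\dim\ms G_x/2}. \]
So the test functions satisfy $f^G(1)=f(1)$.

Let $\Pi$ be an irreducible representation of $G(F)$. The virtual characters ${}^*R_x\tr\Pi^{G_{x,0+}}$ of the groups $L_x$ define a compatible system of linear forms. By Fact \ref{fct:wal}(3) it comes from an invariant distribution $\mc D$ on $L(F)$, and $\tr\Pi(\bar f^G)=\mc D(\bar f)$. The function $f$ has the same orbital integrals as the Euler--Poincar\'e function of $\pi$. The latter is an integral combination of characters of the groups $\ms L_x$, so $\mc D(\bar f)\in\mathbb Z$. By Lemma \ref{lem:crit}, $\mc I\Phi_\pi$ is the character of a discrete series of formal degree $d(\pi)$.

Conversely, let $\Pi$ be a discrete series with parameter $\xi\tau$. The same computation and the Plancherel formula for $L$ give
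\[ d(\Pi)=\sum_\pi d(\pi)\<\Phi_\Pi,\mc I\Phi_\pi\>, \]
summed over the discrete series with parameter $\tau$ of the inner forms of $L$. So $\Phi_\Pi=\mc I\Phi_\pi$ for some $\pi$.\qed

\section{The packets}\label{sec:pack}

\subsection{The parameters}

Let $\phi$ be a discrete parameter with $\phi(W_F)$ bounded. Since $p$ is large, $\phi(P_F)$ lies in a torus and its centralizer is a Levi subgroup $\hat M$; see \cite[\S4.1]{KalSLP}. This subgroup is normalized by $\phi$, so it is dual to a quasi-split twisted Levi subgroup $M$. The group $M$ is elliptic because $\phi$ is discrete.

Choose a tame admissible embedding $\xi_1$ for $M$. The restriction of $\phi$ to $P_F$ is central in $\hat M$. So it agrees with that of $\phi_{X_1}$ for some $X_1$ in the center of the Lie algebra of $M$, unique modulo elements of depth $\geq 0$. Thus
\[ \phi=\xi_1\circ(\phi_{X_1}\cdot\phi_M),\qquad \phi_M\text{ tame}. \]
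We have $\ord d\alpha(X_1)<0$ for all roots outside $M$, since $\hat M$ is the full centralizer of $\phi(P_F)$.

Let $\hat L$ be the centralizer in $\hat M$ of the torus $Z(C_\phi)^\circ$. It contains $C_\phi$ and is normalized by $\phi$. So $\phi_M=\xi_0\circ\phi_L$, for an elliptic twisted Levi subgroup $L\subset M$ and a tame admissible $\xi_0$. The parameter $\phi_L$ is rigid, and $S_\phi=S_{\phi_L}$. Inertia fixes $Z(C_\phi)^\circ$. So no root of $M$ outside $L$ is trivial on the maximal unramified torus of $Z(L)$. As $q$ is large, there is a central $X_0\in\mf l(F)$ of depth $0$ on which all these roots take unit values. This puts $L\subset M$ in the situation of Section \ref{sec:lus}.

For a rigid parameter, a generator of tame inertia has quasi-isolated image. Modulo $Z(\hat G)$ there are boundedly many classes of such elements. Each extends in boundedly many ways to a discrete parameter. This gives the finiteness stated in the introduction.

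\subsection{Stability and endoscopy}

For a collection in $\mc E^0(L)$, put $\Ind=U_{X_1}\circ\mc I$, where $\mc I$ goes from $L$ to $M$.

Let $(H,s,{}^L\eta)$ be a triple with $\phi={}^L\eta\circ\phi^H$. Then $s\in S_\phi\subset\hat L$. Two applications of Section \ref{sec:transl} give groups $H_L\subset H_M\subset H$, a triple $(H_L,s,{}^L\eta_L)$ for $L$, and a parameter $\phi^{H_L}$ with ${}^L\eta_L\circ\phi^{H_L}=\phi_L$. They also give an operator $\Ind^H$ from $H_L$ to $H$.

\begin{thm}\label{thm:ind}
The operator $\Ind$ preserves stability, and $\Tr\circ\Ind^H=\Ind\circ\Tr$ on the stable collections in $\mc E^0(H_L)$. It maps the discrete series of the groups $L_b(F)$ with inertial parameter $\phi_L|_{I_F}$ injectively to discrete series of the groups $G_b(F)$. It multiplies their formal degrees by $\prod_\alpha|d\alpha(X_1)|^{1/2}$, the product being over the roots outside $M$.
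\end{thm}
\pf The first sentence follows from Theorem \ref{thm:lus} and Proposition \ref{pro:comm}. The operator $\mc I$ maps these discrete series injectively to discrete series of depth zero, by Theorem \ref{thm:block}. It remains to treat $U_{X_1}$.

Let $0<r_0<\dots<r_{d-1}$ be the values of $-\ord d\alpha(X_1)$ on the roots outside $M$. Let $M=G^0\subset\dots\subset G^d=G$ be the twisted Levi subgroups such that the roots of $G^i$ are those with $\ord d\alpha(X_1)>-r_i$, for $i<d$. Orthogonal projection to the centers of the $\mf g^i$ gives
\[ X_1=Y_0+\dots+Y_{d-1}+Y_d. \]
Here $Y_d$ is central in $\mf g$. For $i<d$, the element $Y_i$ is central in $\mf g^i$, has depth $-r_i$, and satisfies $\ord d\alpha(Y_i)=-r_i$ for the roots of $G^{i+1}$ outside $G^i$.

We embed the groups successively as in Section \ref{sec:transl}. The conclusions of Lemma \ref{lem:base} pass to the composite, and they are all that was used about the embedding of $M$. Then $U_{X_1}$ is the composite of a twist by a depth zero character, the operators $U_{Y_0},\dots,U_{Y_{d-1}}$, and the twist by $\psi_{Y_d}$. Proposition \ref{pro:pos} applies at each stage. Injectivity holds because $U_{X_1}$ is an isometry.\qed
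\medskip

A \emph{packet} for $\phi$ is an injection $\rho\mapsto\pi_\rho$ from $\mathrm{Irr}(S_\phi)$ to the discrete series of the groups $G_b(F)$, such that $Z(\hat G)^\Gamma$ acts on $\rho$ by $b$. It gives the collections
\[ \Theta^s_\phi=\sum_\rho\tr\rho(s)\,\Phi_{\pi_\rho},\qquad s\in S_\phi. \]
The \emph{endoscopic identities for $\phi$} assert that $\Theta^1_\phi$ is stable, and that $\Tr\Theta^1_{\phi^H}=\Theta^s_\phi$ whenever $\phi={}^L\eta\circ\phi^H$.

\begin{thm}\label{thm:red}
Suppose that a packet is given for every rigid parameter $\phi'$ of each group under consideration. Assume that its members have depth zero and inertial parameter $\phi'|_{I_F}$, and that these packets are compatible with twisting by characters of depth zero. Then $\rho\mapsto\Ind(\pi_\rho)$ defines a packet for every discrete parameter. If the endoscopic identities hold for the rigid parameters, they hold for all discrete parameters.
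\end{thm}
\pf We have $S_\phi=S_{\phi_L}$, and the map $\mathbf B(L)_{\rm bas}\to\mathbf B(G)_{\rm bas}$ is restriction of characters. So Theorem \ref{thm:ind} shows that we get a packet, and $\Theta^s_\phi=\Ind\Theta^s_{\phi_L}$. In particular $\Theta^1_\phi$ is stable. By compatibility with twists, $\Theta^1_\phi$ does not depend on the choice of the embeddings.

Let $\phi={}^L\eta\circ\phi^H$. The centralizer of $\phi^H(P_F)$ is $\hat H_M$. The torus $Z(C_\phi)^\circ$ commutes with $s$, so it lies in the center of $C_{\phi^H}$. Hence the twisted Levi subgroup attached to $\phi^H$ lies in $H_L$, and it is also the one attached to $\phi^{H_L}$. By transitivity of $\mc I$, we have $\Theta^1_{\phi^H}=\Ind^H\Theta^1_{\phi^{H_L}}$. Therefore
\[ \Tr\Theta^1_{\phi^H}=\Tr\Ind^H\Theta^1_{\phi^{H_L}}=\Ind\Tr\Theta^1_{\phi^{H_L}}=\Ind\Theta^s_{\phi_L}=\Theta^s_\phi. \qquad\qed \]

\subsection{Cohomological parameters}

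Assume that $\phi(\mathrm{SL}_2)$ is principal in $\hat L$. The centralizer of a principal $\mathrm{SL}_2$ in $\hat L$ is $Z(\hat L)$. So $\phi_L$ is the Steinberg parameter of $L$, twisted by a tame class in $H^1(W_F,Z(\hat L))$. Let $\nu$ be the corresponding character of the groups $L_b(F)$. We have $S_\phi=Z(\hat L)^\Gamma$, so $X^*(S_\phi)=\mathbf B(L)_{\rm bas}$.

\begin{thm}
For $b\in\mathbf B(L)_{\rm bas}$, the function $\Ind\Phi_{\nu\otimes\mathrm{St}_{L_b}}$ is the character of a discrete series $\pi_b$ of $G_b(F)$. The map $b\mapsto\pi_b$ is a packet for $\phi$. Every parameter $\phi^H$ through which $\phi$ factors is again cohomological, and the endoscopic identities hold for $\phi$, on all strongly regular elements.
\end{thm}
\pf The representation $\nu\otimes\mathrm{St}_{L_b}$ has depth zero and inertial parameter $\phi_L|_{I_F}$. So Theorem \ref{thm:ind} gives the packet.

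On elliptic elements, the character of $\mathrm{St}_{L_b}$ is the constant
\[ (-1)^{\mathrm{rk}_FL_{b,\rm der}}=e(L_b)(-1)^{\mathrm{rk}_FL_{\rm der}}. \]
So $\Theta^1_{\phi_L}$ is a stable collection, and so is $\Theta^1_\phi=\Ind\Theta^1_{\phi_L}$.

Let $\phi={}^L\eta\circ\phi^H$. Since $s$ is central in $\hat L$, we have $\hat L\subset\hat H$ and $C_{\phi^H}=C_\phi$. So $\phi^H$ is cohomological, with twisted Levi subgroup $H_L=L$, and $\Theta^1_{\phi^H}=\Ind^H\Theta^1_{\phi^{H_L}}$.

The embedding ${}^L\eta_L$ is the twist by a central cocycle, corresponding to a character $\nu'$. Transfer from $H_L$ to $L_b$ is then multiplication by $\<b,s\>\nu'$. Hence $\Tr\Theta^1_{\phi^{H_L}}=\Theta^s_{\phi_L}$, and Theorem \ref{thm:ind} gives $\Tr\Theta^1_{\phi^H}=\Theta^s_\phi$ on elliptic elements. Both sides come from discrete series, so by \cite{Art96} the identity holds everywhere.\qed

\end{document}
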